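# Exact Dynamic LIS in $\tilde O(n^{2/5})$ Time, and a Polynomial Lower Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain the exact length of a longest increasing subsequence (LIS) under insertions and deletions in $\tilde O(n^{2/5})$ worst-case time per update. The algorithm is randomized and improves the $\tilde O(n^{2/3})$ bound of Kociumaka and Seddighin. We also give a deterministic algorithm with worst-case update time $\tilde O(\sqrt n)$. In the other direction, update time $O(n^{1/5-\varepsilon})$ is impossible under the Online Matrix–Vector conjecture. Under that conjecture, exact dynamic LIS therefore needs polynomial update time, although it can be approximated in polylogarithmic time.

## 1. Introduction

In *dynamic LIS*, a sequence of length $n$ undergoes insertions and deletions at arbitrary positions. After each update we must report the length $L$ of its longest strictly increasing subsequence.

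**Previous results.** Chen, Chu and Pinsker [6] gave update time $O(L\log(n/L))$, which is linear in the worst case. Kociumaka and Seddighin [12] gave the first sublinear bound, a Monte Carlo algorithm with update time $\tilde O(n^{2/3})$. To our knowledge this is still the best bound, and no deterministic $n^{1-\Omega(1)}$ bound was known. Approximation is much faster: following [15], Gawrychowski and Janczewski [9] maintain a $(1+\delta)$-approximation in time $\mathrm{poly}(\delta^{-1},\log n)$.

Polynomial conditional lower bounds were known only for harder variants, with weighted elements or with subarray queries [10]. They left open whether the exact problem itself has a polylogarithmic solution.

**New results.**

**Theorem 1.** Dynamic LIS has a Monte Carlo algorithm with worst-case update time $\tilde O(n^{2/5})$. For any fixed $c$, each answer is correct with probability at least $1-n^{-c}$.

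**Theorem 2.** Dynamic LIS has a deterministic algorithm with worst-case update time $\tilde O(\sqrt n)$.

In the OMv problem, we receive a Boolean $\nu\times\nu$ matrix and then $\nu$ vectors. Each Boolean matrix–vector product must be output before the next vector arrives. The *OMv conjecture* [11] says that no bounded-error algorithm does this in total time $\nu^{3-\Omega(1)}$. It remains open, unlike the APSP and 3SUM hypotheses [3].

**Theorem 3.** Assume the OMv conjecture and let $\varepsilon>0$. No algorithm for dynamic LIS, even one that errs with probability $1/3$ per answer, has amortized update time $O(n^{1/5-\varepsilon})$. No such algorithm maintains a $(1+\delta)$-approximation, for all $\delta>0$, in amortized time $\delta^{-1/3+\varepsilon}n^{o(1)}$.

The optimal exponent thus lies between $1/5$ and $2/5$, assuming OMv. We do not determine it.

**Overview.** The dynamic programming table for LIS is a network of comparators, in which an update launches two bit flips. If a rectangle contains only increasing subsequences of length at most $\lambda$, we can carry a flip across it in $\tilde O(1)$ time and update its contents in $\tilde O(\lambda)$ time (Section 4). We then tile the table so that a flip crosses only $\tilde O(L/\lambda)$ such rectangles (Section 5).

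This alone does not beat $\sqrt n$ when $L$ is large. In that case many levels of the table are small. We cut at random levels, as in [12], and skip each part that has few points by maintaining it from all its entry points at once (Section 6). The lower bound in Section 7 is independent of the algorithms.

## 2. The grid

We use the word RAM with constant-time comparisons. An *oracle* is a procedure that answers in $\tilde O(1)$ time. Tries and Fenwick trees over polynomial ranges are stored sparsely, so creating or accessing one takes $\tilde O(1)$ time.

An algorithm with $\tilde O(n)$ preprocessing that serves an *epoch* of $t\le n/2$ updates, each in time $T$, yields worst-case update time $\tilde O(T+n/t)$ by background rebuilding [15; 12, Appendix A].

Order the elements by position and by value, breaking ties in value by decreasing position. Willard's list labeling [19] maintains order-preserving integer labels with $O(\log^2 n)$ worst-case relabelings per update. We delete all relabeled elements and then reinsert them. It therefore suffices to handle *point updates*, meaning insertions and deletions, in a set $P\subseteq\{1,\dots,N-1\}^2$ with distinct $x$-coordinates and distinct $y$-coordinates. Here $N=n^{O(1)}$ is a power of two.

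For *vertices* $u,v\in\{0,\dots,N\}^2$, write $u\le v$ or $u<v$ if the inequality holds in both coordinates. A *chain* is a subset of $P$ ordered by $<$. Let $\operatorname{lis}(u,v)$ be the length of a longest chain of points $p$ with $u<p\le v$. Put
$$\operatorname{pen}(u,v)=(u_x-v_x)^++(u_y-v_y)^+,\qquad d=\operatorname{lis}-\operatorname{pen},\qquad F(v)=d((0,0),v).$$
The required answer is $F(N,N)$.

Let $\mathbf 1=(1,1)$. The *cell* $c$ is the unit square with corners $c-\mathbf 1$ and $c$. It is *marked* if $c\in P$.

A *region* consists of two lattice paths with common endpoints, one weakly below the other, and the cells between them. Both paths use only rightward and downward steps. The lower one is the *input path* and the upper one is the *output path*. For a rectangle, the input path consists of the left and bottom sides. We write $\preceq$ for the order along either path. Regions are *order-convex*: if $c\le c'\le c''$ and the cells $c,c''$ belong to a region, so does $c'$.

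A *solution* on a region is an integer function $f$ on its vertices that increases by $0$ or $1$ along every rightward or upward edge and satisfies, for every cell $(x,y)$,
$$f(x,y)=\max\{f(x-1,y),\ f(x,y-1),\ f(x-1,y-1)+[(x,y)\in P]\}.\tag{1}$$
For example, $F$ is a solution.

Give a horizontal edge the *label* $f(\text{right})-f(\text{left})$, and a vertical edge the label $1-f(\text{top})+f(\text{bottom})$. Suppose a cell has left and bottom labels $(\alpha,\beta)$. By (1), its top and right labels are
$$(\alpha,\beta)\ \text{ if it is marked},\qquad(\min(\alpha,\beta),\max(\alpha,\beta))\ \text{ otherwise}.$$
This is the transposition network of Krusche and Tiskin [14]. Any labeling of the input path determines a solution up to an additive constant. When labels change, we keep the value at the first vertex fixed.

Solutions $f_1,\dots,f_D$ are *nested* if every label is nondecreasing in the index. Equivalently, $f_{a+1}-f_a$ is nondecreasing along rightward and downward edges.

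**Lemma 1.** The following hold in every region.

- (a) Flipping one input label flips the labels along one path of cells that moves up and right, and flips exactly one output label. A point update flips neither or both of the top and right labels of its cell. These two flips can be propagated one after the other.
- (b) Solutions that are nested on the input path are nested everywhere.
- (c) For an input vertex $s$, the function $d(s,\cdot)$ is a solution whose input labels are $1$ before $s$ and $0$ after $s$. Every solution satisfies $f(v)=\max_s\{f(s)+d(s,v)\}$, where $s$ ranges over the input path.

*Proof.* Both cell rules are monotone and preserve the number of ones. This gives (a) and (b).

For (c), recurrence (1) is standard at cells $c>s$. No cell of the region satisfies $c\le s$. So on each remaining cell, $d(s,\cdot)$ equals $y-s_y$ or $x-s_x$, and (1) holds there too. On the input path $d=-\operatorname{pen}$, which gives the stated labels. Finally, a maximum of solutions is a solution, and the two sides of the formula agree on the input path. ∎

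Call a matrix *Monge* if its *mixed differences*
$$B[s,t]+B[s+1,t+1]-B[s,t+1]-B[s+1,t]$$
are nonnegative. The *boundary matrix* of a region has entries $d(s,t)$, for $s$ on the input path and $t$ on the output path. It is Monge by Lemma 1(b,c).

## 3. Two tools

### A static oracle

The next lemma adapts the persistent splicing technique of Schmidt [17] and Korogi [13], in the form used by di Gravina and Di Gregorio [7].

**Lemma 2.** Let a region contain $m$ points, and let $s_1\prec\dots\prec s_D$ be input vertices. In $\tilde O(m+D)$ time one can build an oracle for $d(s_a,v)$, for all $a$ and all vertices $v$ of the region.

*Proof.* Extend the region to the top and right sides of its bounding box, marking no further cells. Let $\mathbf f(v)$ be the vector with entries $f_a(v)=d(s_a,v)$. Store vectors as persistent segment trees with additive tags. Reading an entry, adding a constant, and splicing a prefix of one vector to the complementary suffix of another then take $\tilde O(1)$ time.

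Let $U$ consist of the points and the sources $s_a$. The indices with $s_a\le v$ form an interval, on which
$$f_a(v)=\max\{f_a(w):w\in U,\ w\le v\}.$$
The other indices form a prefix on which $f_a(v)=v_y-(s_a)_y$ and a suffix on which $f_a(v)=v_x-(s_a)_x$. These parts are shifts of two fixed vectors. The vector of a source is itself a splice of two such shifts. For a point $p$ we have $\mathbf f(p)=1+\mathbf f(p-\mathbf 1)$.

Sort $U$ by $(y,x)$. If $w$ precedes $w'$, then $\{a:f_a(w)>f_a(w')\}$ is a suffix. Indeed, it is empty if $w\le w'$. Otherwise $w$ is below and to the right of $w'$, and nestedness applies. Suffixes are closed under unions and intersections. So the same property holds between the entrywise maximum over an earlier subset of $U$ and that over a later subset. Two such maxima can therefore be merged by one binary search and one splice.

Now sweep by $x$, keeping a persistent segment tree over the sorted set $U$. Each node stores the entrywise maximum of the vectors of its swept elements. Inserting an element takes $O(\log N)$ merges, and so does obtaining $\mathbf f(v)$ from the version for $v_x$. ∎

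For a rectangle with $m$ points, remove the empty rows and columns and take all input vertices as sources. This gives an oracle for the boundary matrix in $\tilde O(m+1)$ time, a result originally due to Tiskin [18].

### Threshold trees

The following structure is in the style of Overmars and van Leeuwen [16]. Suppose we have oracles for a Monge matrix $B$ and for weights $w$ on a set $K$ of its rows. Given a column $t$, we want to maximize $w(k)+B[k,t]$ over $k\in K$. For any set of rows, the last maximizer is nondecreasing in $t$.

The *threshold tree* has a node for each dyadic interval of rows that meets $K$. A node with two children stores a *threshold*: the first column at which the last maximizer among its rows in $K$ lies in its second child, or $\infty$ if there is none.

The maximizer below any node is found by one descent. Hence a threshold can be computed in $\tilde O(1)$ time by binary search, once the thresholds below it are known. We will repeatedly use this observation:

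> $(\ast)$ A node's threshold does not change if the same function of $t$ is added to $w(k)+B[k,t]$ for all its rows $k$.

In particular, inserting a row, or adding a constant to the weights of a suffix of rows, requires recomputing only one root-to-leaf path.

## 4. Rectangles with short chains

Throughout this section, $R$ is a rectangle whose columns form a dyadic interval. It initially contains $m$ points, and its chains never have more than $\lambda\ge1$ points.

For a point update at $p$, let $I$ be the interval of input vertices $s<p$, and let $J$ be the interval of output vertices $t\ge p$. The change $\Delta$ of the boundary matrix vanishes outside $I\times J$. Its entries lie in $\{0,1\}$ for an insertion and in $\{0,-1\}$ for a deletion. A *block* is a matrix that is constant on a product of two intervals and zero elsewhere.

**Lemma 3.** Before and after an update, the boundary matrix has $O(\lambda)$ nonzero mixed differences inside $I\times J$. After $\tilde O(m+1)$ preprocessing, an oracle for the boundary matrix can be maintained in $\tilde O(\lambda)$ time per point update. Each update returns $\Delta$ as a sum of $O(\lambda)$ blocks inside $I\times J$.

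*Proof.* On $I\times J$ the entries lie in $[0,\lambda]$. The mixed differences are nonnegative integers, and their sum over any submatrix telescopes to four entries. So their total is at most $2\lambda$, and repeated halving finds all the nonzero ones with $\tilde O(\lambda)$ entry queries.

The first row of $I\times J$ is monotone along each side of $R$, and so is the first column. Their $O(\lambda)$ steps are found by binary search. Thus $\tilde O(\lambda)$ entry queries express the restriction to $I\times J$ as a sum of $O(\lambda)$ blocks. Doing this for the old and new matrices gives $\Delta$.

Halve $R$ recursively by vertical lines. For each resulting rectangle, keep a static oracle for its initial matrix, and record the later blocks in a two-dimensional Fenwick tree. Empty rectangles are created when first needed. An update visits the $O(\log N)$ rectangles containing $p$, from smallest to largest. For each one, with its own $I$ and $J$, it remains to build a temporary oracle for the *new* entries on $I\times J$ in $\tilde O(\lambda)$ time.

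This is trivial for a single column. Otherwise the two halves have already been updated, and they answer any query whose ends lie in one half. For $s$ in the left half and $t$ in the right half, let $z_y$ be the vertex of the dividing line at height $y$. Then
$$d(s,t)=\max_y\{d(s,z_y)+d(z_y,t)\}.$$
Here "$\le$" follows by cutting an optimal chain, and "$\ge$" follows from Lemma 1(c) in the right half.

Consider the terms with $y\ge p_y$. By nestedness, the increment $d(s,z_y)-d(s,z_{y-1})\in\{0,1\}$ is nonincreasing in $s$. For the first $s\in I$, at most $\lambda$ heights $y>p_y$ have increment $1$. Let $K$ consist of these heights and $p_y$. Any other height $y>p_y$ can be ignored for all $s\in I$, because $y-1$ is at least as good.

Build a threshold tree on the rows $z_y$, $y\in K$, of the right half's matrix, with weights $d(s,z_y)$ for the first $s\in I$. As $s$ advances, each of the at most $\lambda$ increments drops at most once, at a position found by binary search. By $(\ast)$, each drop changes one path of the tree. Keeping all versions by path copying gives an oracle for the maximum over $y\ge p_y$.

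The terms with $y\le p_y$ are handled in the same way after rotating the plane by $180^\circ$, which exchanges the roles of $s$ and $t$. ∎

**Lemma 4.** If $s\preceq s'\preceq s''$ and $t\preceq t'\preceq t''$, and both $\Delta[s,t]$ and $\Delta[s'',t'']$ are nonzero, then $\Delta[s',t']\ne0$.

*Proof.* Work in the instance that contains $p$. View chains as monotone lattice paths that gain $1$ for each diagonal step through a marked cell. An entry of $\Delta$ in $I\times J$ is nonzero exactly when every optimal path uses the diagonal of $p$.

Suppose an optimal path $\gamma$ from $s'$ to $t'$ avoids this diagonal. By symmetry, assume the diagonal lies on the lower right side of $\gamma$. An optimal path from $s$ to $t$ starts and ends weakly on the upper left side of $\gamma$, and it uses the diagonal. So it meets $\gamma$ both before and after the diagonal. Replacing the part in between by the corresponding part of $\gamma$ gives an optimal path that avoids $p$, a contradiction. ∎

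The next lemma is the main step. Its preprocessing time does not depend on $D$, and its update time is $\lambda+D$ rather than $\lambda D$.

**Lemma 5.** Let $f_1,\dots,f_D$ be nested solutions on $R$, with an oracle for their initial input values. After $\tilde O(m+1)$ preprocessing one can support the following operations, each of which reports all flipped output labels.

1. Flip an input label of one $f_a$, in $\tilde O(1)$ time.
2. Perform a point update in $\tilde O(\lambda+D)$ time, provided the solutions are nested at that moment.

*Proof.* We obtain an input value of $f_a$ as its initial value plus a prefix sum of the signed flips. Maintain $d$ by Lemma 3, and put $M=d-3N\operatorname{pen}$. This matrix is Monge, because $-\operatorname{pen}$ is the boundary matrix of the empty point set. Tracing (1) backwards shows that the maximum in Lemma 1(c) is attained at some $s\le t$. So for every output vertex $t$,
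$$f_a(t)=\max_s\{f_a(s)+M[s,t]\}.\tag{2}$$
In (2), a row with a smaller penalty always beats a row with a larger one.

Let $(x_0,y_0)$ be the lower left corner of $R$. Every point $q$ that is or has been in $R$ defines a *left site* $(x_0,q_y-1)$ and a *bottom site* $(q_x-1,y_0)$. Sliding $s\le t$ away from the corner along its side does not decrease $f_a(s)$. It does not change $M[s,t]$ until $s$ passes a site or ceases to satisfy $s\le t$. So the maximum is attained at a site, at $(x_0,t_y)$, or at $(t_x,y_0)$.

For each $a$ we use one threshold tree for the left sites and one for the bottom sites. These evaluate (2) in $\tilde O(1)$ time. The shapes of the trees do not depend on $a$, so we store each shape once. At a node $\xi$ we store the threshold $\theta_\xi(a)$ as a list of constant runs in a balanced search tree.

When the solutions are nested, the last maximizer is nondecreasing in $a$, so $\theta_\xi$ is nonincreasing. Hence, if $\theta_\xi$ takes $k$ values on an interval of indices, binary search computes it on that interval in $\tilde O(k)$ time from the thresholds below $\xi$.

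*Preprocessing.* It suffices to show that $\theta_\xi$ takes $O(k)$ values when $\xi$ has $k$ sites. By symmetry, let them be left sites, with extreme heights $y^-\le y^+$. At most $k$ points have height in $(y^-,y^+]$. There are three ranges of columns.

- While $t_y\ge y^+$, the difference between the two extreme sites' rows of $M$ lies in $[0,k]$ and is monotone in $t$. Where it does not change, all mixed differences between these rows vanish, so the maximizers do not change.
- While $y^-\le t_y<y^+$, only sites $s\le t$ can win. This set of sites and its entries change only $O(k)$ times.
- While $t_y<y^-$, the lowest site wins.

So there are $O(k)$ possible thresholds, whatever the weights are. Summing over the nodes gives $\tilde O(m+1)$ time.

*Flips.* By $(\ast)$, we recompute $\theta_\xi(a)$ along at most one path in each tree. The new output function minus the old one is $0$ before the flipped output edge and $\pm1$ after it. We keep the overwritten thresholds temporarily and find this edge by binary search.

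*Point updates: repairing the trees.* First add the sites of $p$, at cost $\tilde O(D)$. Then obtain $\Delta$ from Lemma 3. We change the matrix in two steps, from $M$ to $M+\Delta/2$ to $M+\Delta$. All three matrices are Monge and have $O(\lambda)$ nonzero mixed differences in $I\times J$. In each step we repair the trees from the bottom up.

By $(\ast)$, only nodes whose row interval is split by a row boundary of some block need repair. There are $\tilde O(\lambda)$ such nodes. Only $O(\log N)$ of them have intervals not contained in $I$, and we recompute those fully, at cost $\tilde O(D)$ each.

Now let the interval of $\xi$ lie in $I$. Let $J^+$ be $J$ together with the next column. Columns outside $J$ do not change. So a threshold outside $J^+$ stays fixed, and a threshold in $J^+$ stays in $J^+$. We recompute $\theta_\xi$ only on the interval of indices whose old threshold lies in $J^+$, and replace that part of its list by splitting and joining.

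Apart from the two ends of $J^+$, a column $t$ can be a new threshold only if there is a nonzero mixed difference between columns $t-1,t\in J$ within the interval of $\xi$. Nodes of equal depth have disjoint intervals. So there are $O(\lambda)$ new runs per depth, and each step takes $\tilde O(\lambda+D)$ time.

*Point updates: finding the output flips.* Between the two steps, do the following for each $a$. Let $\alpha(t)$ be any maximizer of $f_a(s)+M[s,t]+\Delta[s,t]/2$ over the input path. One can be found in $\tilde O(1)$ time as above. We claim that
$$f_a^{\rm new}(t)-f_a^{\rm old}(t)=\Delta[\alpha(t),t].\tag{3}$$
Consider an insertion. If some old maximizer has $\Delta=1$, the maximum rises by one, and $\alpha(t)$ is such a maximizer. Otherwise the maximum stays the same. By integrality, rows with $\Delta=1$ then remain at least $1/2$ below it in the intermediate matrix. A deletion is the same with old and new exchanged. This proves (3).

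By Lemma 1(a), the columns where (3) is nonzero form an interval. Suppose it is nonempty, with last column $t^*$. Call $t$ *early* if $\Delta[s',t']\neq0$ for some $s'\succeq\alpha(t)$ and $t'\succeq t$. This is tested by one range sum in a two-dimensional Fenwick tree holding the blocks of $\Delta$.

We show that $t$ is early if and only if $t\preceq t^*$. By the Monge property, if maximizers of two columns appear in the opposite order to the columns, then both rows maximize both columns.

- If $t\preceq t^*$, the later of $\alpha(t),\alpha(t^*)$ maximizes column $t^*$. By (3) its entry of $\Delta$ in that column is nonzero, so $t$ is early.
- If $t\succ t^*$, the earlier of the two maximizes column $t^*$ and has a nonzero entry there. Since $\Delta[\alpha(t),t]=0$, Lemma 4 shows that $t$ is not early.

Binary search therefore finds $t^*$. We check the result with (3), and if the check fails, the interval is empty. A second binary search, using (3), finds the start of the interval. Its two ends give the flipped labels. ∎

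## 5. General regions

Let a region be given by the corners of its two paths. Let $f_0(v)$ be the length of a longest chain among the region's initial points that are $\le v$. This is the solution that vanishes on the input path. Lemma 2, applied to these points in the whole grid with the origin as the only source, gives an oracle for it.

We use two modes.

- In *flip mode* there is $D=1$ solution, initially $f_0$, and its input labels may be flipped.
- In *source mode* the solutions are $d(s_a,\cdot)$, for fixed input vertices $s_1\prec\dots\prec s_D$.

A *simulator* reports the flipped output labels after each operation and provides an oracle for the solutions on the output path.

**Proposition 6.** Let a region have $m$ points and corners in total, with chains of length at most $\Lambda$, and let $1\le\lambda\le\Lambda$. In either mode there is a deterministic simulator with preprocessing time $\tilde O(m+D)$. It supports $\lambda$ point updates, each in $\tilde O(\lambda+D\Lambda/\lambda)$ time. In flip mode it also supports any number of flips, each in $\tilde O(\Lambda/\lambda)$ time.

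*Proof.* Partition the cells $c$ into $O(\Lambda/\lambda)$ *bands* according to $\lfloor f_0(c)/\lambda\rfloor$. Each band is order-convex. Since $f_0$ strictly increases along chains of initial points, chains in a band have at most $2\lambda$ points throughout.

We split each band into rectangles with low crossing number (compare [4]). For a dyadic interval $X$ of columns, let $Y(X)$ be the set of rows $y$ such that the band contains $X\times\{y\}$. Each column meets the band in an interval, found by binary search. By order-convexity, $Y(X)$ is the intersection of the intervals of the two end columns of $X$.

Let $\hat X$ be the dyadic parent of $X$, with $Y(\hat X)=\emptyset$ at the root. The set $X\times(Y(X)\setminus Y(\hat X))$ consists of at most two rectangles, which we call *tiles*. The tiles partition the band, and the tile containing a given cell can be found in $\tilde O(1)$ time.

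A path of cells moving up and right meets a band in a subpath, say from $c$ to $c'$. The whole box between $c$ and $c'$ lies in the band. If a tile with columns $X$ meets this box, then $\hat X$ meets $[c_x,c'_x]$ but is not contained in it. So $\hat X$ contains $c_x$ or $c'_x$. The path therefore meets $O(\log N)$ tiles per band, and it enters each tile at most once.

Lemma 2 gives an oracle for the initial solutions. Apply Lemma 5 to each tile that contains a point, in total time $\tilde O(m)$. Every other tile is initialized on first use, in $\tilde O(1)$ time.

A flip is passed from tile to tile until it leaves the region, which takes $\tilde O(\Lambda/\lambda)$ time. A point update is performed in its tile and launches at most $2D$ flips, which we propagate one at a time. When no flip is pending, adjacent tiles agree on all labels, so together they represent the correct solutions. In particular, the solutions are nested whenever a point update begins.

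An output value is its initial value plus a prefix sum of the signed flips that have left the region. ∎

**Proof of Theorem 2.** Apply Proposition 6 in flip mode to the whole grid, with $\Lambda=n$ and $\lambda=\lceil\sqrt n\rceil$. Use epochs of $\lambda$ point updates. ∎

From now on, let $\mu=\lceil n^{1/5}\rceil$.

**Corollary 7.** Suppose a region always has $O(\mu^4)$ points and corners, and chains of length $O(\mu^3)$. Suppose that $D\le\mu$ and that there are $O(\mu^3)$ flips in total. Then it has a simulator with preprocessing time $\tilde O(m+D)$ that supports flips in $\tilde O(\mu)$ time and any number of point updates in $\tilde O(\mu^2)$ time each. Both bounds are worst-case.

*Proof.* Use Proposition 6 with $\lambda=2\mu^2$, in phases of $\mu^2$ point updates. At the start of a phase, take a persistent snapshot and start a background job. The job builds a fresh simulator for the snapshot and replays all earlier flips, which takes $\tilde O(\mu^4)$ time. It then performs the operations that have arrived since the snapshot.

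Each arriving operation gives the job as much time as the bound on its own cost. Each point update also gives it a $1/\mu^2$ share of the building and replay time. So the fresh simulator has caught up by the end of the phase, and it serves the next phase. It sees at most $\lambda$ point updates. ∎

## 6. Proof of Theorem 1

We handle an epoch of $\mu^3$ point updates with $\tilde O(n)$ preprocessing and $\tilde O(\mu^2)$ time per update. Since $n/\mu^3\le\mu^2$, this proves the theorem.

### Levels and hubs

Let $F_0$ be $F$ at the start of the epoch, and let $L=F_0(N,N)$. For $1\le j\le L$, *level* $j$ is the antichain of initial points with $F_0=j$. Let level $0$ be $\{(0,0)\}$ and level $L+1$ be $\{(N,N)\}$.

Let $\pi_j$ be the lattice path from $(0,N)$ to $(N,0)$ that separates the cells with $F_0(c-\mathbf 1)<j$ from the others. Level $j$ lies on $\pi_j$. The cells above $\pi_j$ are exactly the cells $c>a$ for some $a$ in level $j$.

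Divide levels $1,\dots,L$ into groups $1,\dots,k$ of $4\mu^3$ consecutive levels, followed by an incomplete, possibly empty, group $k+1$. Let $m_i$ be the number of points in group $i$, with $m_0=0$.

For $1\le i\le k$, at least $2\mu^3$ levels of group $i$ have at most $m_i/(2\mu^3)$ points. Choose $C\log n$ of these levels independently and uniformly, where $C$ is a large constant. Call the chosen family $\mathcal H_i$. Let $\mathcal H_0$ consist of level $0$, and let $\mathcal H_{k+1}$ consist of level $L+1$.

The vertices of the chosen levels are the *hubs*. They remain hubs even if their points are deleted. There are $\tilde O(n/\mu^3)=\tilde O(\mu^2)$ hubs. The following is a variant of the sampling argument of [12].

**Lemma 8.** With probability at least $1-n^{-c}$, the following holds throughout the epoch. For every $0\le i\le k$ and every hub $b$ of $\mathcal H_{i+1}$, some hub $a$ of $\mathcal H_i$ satisfies $F(b)=F(a)+d(a,b)$.

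*Proof.* The case $i=0$ is trivial. Otherwise fix a time and a possible hub $b$, and put $j=F_0(b)\ge4\mu^3i$.

Suppose there have been $\tau_1$ deletions and $\tau_2$ insertions. A current longest chain of points $\le b$ has at least $j-\tau_1$ points. At least $j-\tau_1-\tau_2\ge j-\mu^3$ of them are initial points, and these lie in distinct levels among $1,\dots,j$. So the chain misses at most $\mu^3$ levels of group $i$.

Each sampled level therefore contains a point $a$ of this chain with probability at least $1/2$, and any such $a$ satisfies the claim. Take a union bound over all times and all $b$. ∎

### Strips

For each $i$, each level $S\in\mathcal H_i$ and each level $T\in\mathcal H_{i+1}$, the *strip* $(S,T)$ is the region between their two paths. It has $O(m_i+m_{i+1}+1)$ initial points and corners. Its chains have length at most $9\mu^3$ throughout the epoch. Every cell lies in $O(\log^2n)$ strips, which are determined by $F_0(c-\mathbf 1)$.

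After each update we compute $F$ at all hubs, in increasing order of $i$. Given $F$ on $S$, the strip $(S,T)$ will return, for each $b\in T$, a value $\varphi(b)$ with
$$\max_{a\in S}\{F(a)+d(a,b)\}\ \le\ \varphi(b)\ \le\ F(b).\tag{4}$$
By Lemma 8, $F(b)$ is then the maximum of these values over $S\in\mathcal H_i$. There are two kinds of strips.

**Thin strips: $m_i+m_{i+1}\le\mu^4$.** Here $|S|\le\mu$. Apply Corollary 7 in source mode with sources $S$. This gives an oracle for the Monge matrix $F(a)+d(a,b)$ on $S\times T$. Its column maxima are found with $O(|S|+|T|)$ oracle calls by the SMAWK algorithm [2]. They satisfy (4) by Lemma 1(c).

**Thick strips: $m_i+m_{i+1}>\mu^4$.** We maintain one solution $\varphi$ that equals $F$ on $S$. Between consecutive vertices $a,a'$ of $S$, the input path runs right to a corner $z$ and then down. Put $g=F(a')-F(a)$.

- If $g\ge0$, let $\varphi$ rise by one on each of the last $g$ edges before $z$.
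- If $g<0$, let $\varphi$ fall by one on each of the first $|g|$ edges after $z$.

On all other input edges, $\varphi$ is constant.

The function $F$ is monotone with increments at most one, and $F(z)\ge\max(F(a),F(a'))$. So the required edges exist, and $\varphi\le F$ at every input vertex that is $\ge$ some vertex of $S$. These include all input vertices that are corners of cells of the strip. Induction using (1) gives $\varphi(b)\le F(b)$. Lemma 1(c) gives the other inequality in (4).

By Lemma 1(a) for the whole grid, a point update changes at most two labels of $F$ on the strip's input path. So the absolute changes of the differences $g$ sum to at most two. Hence at most two input labels of $\varphi$ flip per update.

To maintain $\varphi$, cut the strip by vertical lines into $O((m_i+m_{i+1})/\mu^4)$ *pieces*, each with $O(\mu^4)$ initial points and corners. Apply Corollary 7 in flip mode to each piece.

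Initially $\varphi$ is constant on the strip's input path, so it equals the strip's $f_0$ plus a constant. It has $O(\mu^3)$ nonzero increments on each cutting line. We find them by binary search and load them as flips into the piece to the right, discarding the reported outputs. This takes $\tilde O(\mu^4)$ time per piece.

Afterwards, flips are passed from piece to piece. Each piece receives at most four flips per update, and so $O(\mu^3)$ in total. Flips that leave the strip are recorded in a Fenwick tree. Together with the oracle for $f_0$ and the value of $F$ at the first vertex of $S$, this gives each $\varphi(b)$ in $\tilde O(1)$ time.

### Running time

The strips have total size $\tilde O(n)$, and there are $\tilde O(n/\mu^4)=\tilde O(\mu)$ pieces. So preprocessing takes $\tilde O(n)$ time. An update consists of:

- $\tilde O(1)$ point updates in simulators, each costing $\tilde O(\mu^2)$;
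- $O(1)$ flips in each of the $\tilde O(\mu)$ pieces, each costing $\tilde O(\mu)$;
- $\tilde O(1)$ further work for each of the $\tilde O(\mu^2)$ hubs.

The total is $\tilde O(\mu^2)=\tilde O(n^{2/5})$.

If the event of Lemma 8 fails, the computed values might call for an impossible input, or for more than two flips in a strip. In that case we answer arbitrarily for the rest of the epoch. The time bound therefore always holds. ∎

## 7. Proof of Theorem 3

Known reductions use subarray queries or large weights to force the endpoints of a chain. Here we have only unit changes and one global answer. We use $q^3$ lines, each passing through $q$ points of a grid, as in Elekes's incidence configuration [8]. A quadratic cost keeps the optimal chain close to one selected line, and we can visit all the lines with $O(q^3)$ updates. The idea of rewarding turns in a weighted grid comes from [1, 10].

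### From lattice paths to LIS

Consider paths with unit right and up steps between the lower left and upper right corners of a lattice rectangle. Name each horizontal edge by its right endpoint $(X,Y)$. It has a *weight* $w\in\mathbb Z_{\ge0}$ and a *bonus* in $\{0,1\}$. There are no bonuses in the bottom row. A path collects the weight of each horizontal edge it uses, and also its bonus if the preceding step was vertical.

**Lemma 9.** The maximum value of a path equals the LIS length of a sequence whose length is the sum of all weights and bonuses. Changing a weight by one is one insertion or deletion.

*Proof.* Use lexicographically ordered tuples as coordinates. For the edge $(X,Y)$, create the regular points
$$\big((X,-Y,j),\ (Y,1,X,j)\big),\qquad j=1,\dots,w.$$
If it has a bonus, also create the point $\big((X,-Y,0),(Y,0,-X,0)\big)$.

The points of one edge form a chain. For distinct edges, a point of $(X,Y)$ precedes a point of $(X',Y')$ exactly when $X<X'$ and either $Y<Y'$, or $Y=Y'$ and the second point is regular. So the points collected by a path form a chain.

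Conversely, given a chain, connect its edges in order, always going first right and then up. The resulting path collects every point of the chain. ∎

### Quadratic costs

Fix positive integers $\ell,Q,W,\sigma$. For each *layer* $r=1,\dots,\ell$, fix integer *rewards* $\rho_r(z)\ge0$ and values $e_r(z,z')\in\{0,1\}$. The latter vanish unless $0\le z<z'\le W$ and $z'-z<Q$.

Take the rectangle from $(-W,0)$ to $(\ell Q,W)$. The *time* of a vertex or horizontal edge $(X,Y)$ is $X+Y$.

- A horizontal edge at time $(r-1)Q+\tau$, with $1\le\tau\le Q$, has weight $2\tau-1+[\tau=Q]\rho_r(Y)$ and bonus $e_r(Y-\tau+1,Y)$.
- The $W$ edges of the bottom row with time at most $0$ have weight $2\sigma$. So do the $W$ edges of the top row with time greater than $\ell Q$.
- All other weights and bonuses are zero.

For heights $0\le z_0\le\dots\le z_\ell\le W$, define
$$\Phi(z)=\sum_{r=1}^{\ell}\Big(\rho_r(z_r)+e_r(z_{r-1},z_r)-(z_r-z_{r-1}-\sigma)^2\Big).$$

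**Lemma 10.** A path with height $z_r$ at each time $rQ$ has value at most $2\sigma W+\ell(Q^2+\sigma^2)+\Phi(z)$. If all $z_r-z_{r-1}<Q$, some path attains this value.

*Proof.* The best value before time $0$ is $2\sigma(W-z_0)$. The best value after time $\ell Q$ is $2\sigma z_\ell$.

In layer $r$, the path makes $k=z_r-z_{r-1}$ vertical steps. If they all come first, it collects at most
$$Q^2-k^2+e_r(z_{r-1},z_r)+\rho_r(z_r),$$
with equality when $k<Q$. Otherwise, suppose $j\ge1$ of them come after some horizontal step of the layer. The path then loses at least $2j$ more in weights and collects at most $j+1\le2j$ bonuses, so it does no better.

Sum over the layers, using $2\sigma k-k^2=\sigma^2-(k-\sigma)^2$. ∎

### Encoding OMv

By padding, let the Boolean matrix $A$ have dimension $\nu=q^3$. Index its rows by $(x,s)$, with $q<x\le q+q^2$ and $1\le s\le q$. Index its columns by $(r,c)$, with $1\le r\le q$ and $c\in\mathbb Z_{q^2}$.

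We keep one LIS instance for each shift $\eta\in\mathbb Z_{q^2}$. In it, row $(x,s)$ is responsible for the $q$ entries
$$A_{x,s,r}=A\big[(x,s),\,(r,a_r+\eta)\big],\qquad a_r=x+(2r-1)s,\qquad r=1,\dots,q.$$
As $\eta$ varies, these entries cover the whole row.

Set $\ell=2q+1$, $Q=4q+2$ and $W=16q^2$. For the current vector $v$, define the instance as follows. All unspecified values are zero.

- In odd layers, every multiple of $4$ has reward $5$.
- In layer $2r$, put $\rho_{2r}(4a)=1$ and $\rho_{2r}(4a+1)=3-v[(r,a+\eta)]$ for all $a$.
- For all $x,s,r$, put $e_{2r}\big(4(a_r-s),\ 4a_r+A_{x,s,r}\big)=1$.

For fixed $r$, the two arguments of $e_{2r}$ determine $(x,s)$, so different rows do not interfere. To *select* row $(x,s)$, set $\sigma=4s$ and add $1$ to $\rho_1(4x)$.

**Lemma 11.** With row $(x,s)$ selected, $\Phi\le7q+6$. Equality is attainable if and only if there is no $r$ with $A_{x,s,r}=v[(r,a_r+\eta)]=1$. It is then attained with all steps smaller than $Q$.

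*Proof.* For $1\le r\le q$, put
$$\Phi_r=\rho_{2r}(z_{2r})+e_{2r}(z_{2r-1},z_{2r})-(z_{2r}-z_{2r-1}-\sigma)^2-(z_{2r+1}-z_{2r}-\sigma)^2.$$
Then $\Phi$ is the sum of the $\Phi_r$ and the rewards in the $q+1$ odd layers, minus $(z_1-z_0-\sigma)^2$. Always $\Phi_r\le4$.

Suppose $z_{2r-1}$ and $z_{2r+1}$ are multiples of $4$, and let $i=z_{2r}\bmod4$. If $i\ge2$, then $\Phi_r\le1$. If $i=0$, the reward is $1$. If $i=1$, the reward is at most $3$ and both squares are at least $1$. So $\Phi_r\le2$, with equality exactly when all of the following hold:

- $i\in\{0,1\}$, $\ z_{2r}=z_{2r-1}+\sigma+i$, and $z_{2r+1}=z_{2r-1}+2\sigma$;
- $e_{2r}(z_{2r-1},z_{2r})=1$;
- if $i=1$, the corresponding entry of $v$ is $0$.

If $k\ge1$ of the heights in odd layers are not multiples of $4$, then at most $2k$ terms $\Phi_r$ exceed $2$. In that case
$$\Phi\le5(q+1-k)+1+2q+4k<7q+6.$$

Otherwise $\Phi\le7q+6$, with equality exactly when $z_1=4x$, $z_0=4(x-s)$, and every $\Phi_r=2$. These conditions force $z_{2r-1}=4(a_r-s)$ and $z_{2r}=4a_r+A_{x,s,r}$. They can be met exactly when $A_{x,s,r}=1$ implies $v[(r,a_r+\eta)]=0$ for every $r$. The resulting heights lie in $[0,W]$, and the steps lie in $[3,4q+1]$. ∎

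By Lemmas 9–11, one LIS value tells us whether the selected row has a common $1$ with $v$ among its $q$ entries. Taking the disjunction over all shifts gives that row's entry of $Av$.

### Cost

Each instance has $n=O(\ell WQ^2)=O(q^5)$ elements, and its LIS length is $O(q^3)$. Building all $q^2$ instances takes $O(q^7)$ insertions.

For each vector, each instance needs the following updates.

- Loading $v$ takes $O(q^3)$ updates.
- We visit the rows in increasing order of $s$. Moving the extra reward takes two updates per row, or $O(q^3)$ in total.
- Each of the $q$ changes of $\sigma$ takes $O(W)=O(q^2)$ updates, and resetting $\sigma$ at the end takes $O(q^3)$.

Over $q^3$ vectors and $q^2$ instances, this is $O(q^8)$ updates. Positions in the sequences are found with a search tree, and errors are suppressed by a majority vote over $O(\log q)$ independent copies.

Amortized update time $O(n^{1/5-\varepsilon})$, where we may assume $\varepsilon<1/5$, would therefore solve OMv in time
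$$\tilde O(q^{9-5\varepsilon})=\tilde O(\nu^{3-5\varepsilon/3}).$$
Finally, a $(1+\delta)$-approximation with a sufficiently small $\delta=\Theta(q^{-3})$ determines these LIS lengths exactly. Update time $\delta^{-1/3+\varepsilon}n^{o(1)}$ would then solve OMv in time $\nu^{3-\varepsilon+o(1)}$. Both conclusions contradict the OMv conjecture. ∎
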